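\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ko}{\mathcal O}
\newcommand{\kt}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}

\begin{document}

\title{Uniruled divisors on Calabi--Yau double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational curves are expected to be Zariski dense on every Calabi--Yau manifold. We prove this for a Zariski open set of Calabi--Yau double covers of $\PP^n$, for all $n\geq3$ and over any algebraically closed field of characteristic different from two, including $\bar\QQ$ and $\bar\FF_p$. In fact, these varieties contain infinitely many uniruled divisors. The divisors are obtained by smoothing long chains of rational curves that are symmetric under the covering involution.
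\end{abstract}
\maketitle

\subsection{}
Let $X$ be a Calabi--Yau manifold of dimension $n\geq2$ over an algebraically closed field $k$. So $X$ is smooth, projective and simply connected, $\omega_X\cong\ko_X$, and $H^j(X,\ko_X)=0$ for $0<j<n$. A folklore conjecture predicts:

\begin{conjecture}\label{conj}
The union of all rational curves on $X$ is Zariski dense.
\end{conjecture}

The usual way to produce rational curves of large degree is to construct them on a special variety and deform them to nearby ones. This discards a closed subset of the moduli space for every degree. The outcome is a statement about the \emph{very general} member of a family, which need not apply to a single variety over $\bar\QQ$ or $\bar\FF_p$. The difficulty is most serious in Picard number one, where there is no fibration to work with.

\subsection{}
From now on ${\rm char}(k)\neq2$. Let $\pi:X\to\PP^n$ be the double cover branched along a smooth hypersurface $B$ of degree $2n+2$, and let $\iota$ be the covering involution. For $n\geq3$ this is a Calabi--Yau manifold of Picard number one. For $n=3$ one obtains the $149$-dimensional family of double octics. Degrees of curves are taken with respect to $\pi^*\ko(1)$.

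Our main result proves Conjecture \ref{conj} on a Zariski open subset of each of these families. It does so in a strong form, for rational curves on a Calabi--Yau manifold are only expected to move in dimension $n-3$.

\begin{theorem}\label{thm:main}
Let $n\geq3$. There exists a dense Zariski open subset $U\subset|\ko_{\PP^n}(2n+2)|$ such that for every $B\in U$ the double cover $X$ contains infinitely many uniruled prime divisors.

More precisely, for every $d\geq2$ there is a prime divisor in $X$ swept out by an $(n-2)$-dimensional family of immersed $\iota$-invariant rational curves of degree $2d$ with normal bundle $\ko^{\oplus n-2}\oplus\ko(-2)$. Given a closed subset $W\subsetneq X$, for all $d\gg0$ this divisor can be chosen not to be contained in $W$.
\end{theorem}

In particular, the theorem applies to double covers defined over $\QQ$ and over finite fields. In positive characteristic the general $X$ is not uniruled, see Remark \ref{rem:ord}, so the statement has content there as well.

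\subsection{}
For $n=2$ the double covers are K3 surfaces of degree two. For those of Picard number one in characteristic zero, Conjecture \ref{conj} is due to Bogomolov, Hassett, and Tschinkel \cite{BHT}. After work of Li and Liedtke \cite{LL}, it was proved for all K3 surfaces in characteristic $\neq2,3$ by Chen, Gounelas, and Liedtke \cite{CGL}. In Picard number one these proofs rely on the jumping of the Picard number modulo primes, which is not available for $n\geq3$.

In higher dimension, Clemens \cite{Cl} found infinitely many rational curves on the very general quintic threefold. Zariski density for the very general Calabi--Yau hypersurface is proved in \cite[Thm.\ 14]{HT}. For the double covers above, it is known that lines tangent to $B$ at $n-1$ points give a covering family of elliptic curves, and that lines tangent at $n$ points give a uniruled divisor. Thus the analogue of Clemens' finiteness conjecture fails for double octics, see Voisin's lectures \cite{V1} and, for the relation to Lang's conjecture, \cite{V2}. Theorem \ref{thm:main} shows that it fails in all even degrees and that infinitely many divisors occur. We have not found this in the literature even for very general $B$.

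\subsection{}
In the proof $X$ is never deformed. We start from the preimages of two incident lines, tangent to $B$ at $n$ and at $n+1$ points. Finitely many open conditions on these two lines define $U$, see Section \ref{sec:special}. The first line gives a rational curve with $n$ nodes, and each reduced word in the nodes describes a chain of copies of its normalization. The second line gives two conjugate rational curves, which we attach to the ends of the chain. If the word is a palindrome, then $\iota$ acts on the resulting stable map, trivially on its deformations and by $-1$ on its obstructions. Hence the chain is unobstructed, and it smoothes in a family that sweeps out a divisor, see Section \ref{sec:stable}. On the other hand, we show in Section \ref{sec:words} that a fixed divisor accounts for an exponentially small proportion of the words.

Chains of copies of the normalization of a nodal rational curve are a known device on K3 surfaces, see \cite{BL,BHT,LL}. Huybrechts and Kemeny \cite[Sect.\ 2, 3]{HK} use them to produce families of curves invariant under a symplectic involution. As in those papers, we compute the normal bundle of a chain one component at a time.

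We do not prove the conjecture for \emph{every} smooth $B$. This point, and double covers of other Fano manifolds, are discussed in Section \ref{sec:comments}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chains of rational curves in a divisor}\label{sec:words}

In this section and the next, $X$ is any smooth projective variety of dimension $n\geq3$ with $\omega_X\cong\ko_X$, and $\iota$ is an involution of $X$ whose fixed locus is a divisor.

Let $N$ be a vector bundle on a smooth curve, with fibres $N(x)$. Suppose that a line $v_x\subset N(x)$ is given for every $x$ in a finite set $S$. We write $N[S]$ for the sheaf of rational sections of $N$ that are regular outside $S$ and have at most a simple pole in the direction $v_x$ at each $x\in S$. A homomorphism $N\to\ko$ extends to $N[S]$ if and only if it annihilates all the $v_x$.

We fix an unramified morphism
$$c:C\cong\PP^1\to X$$
with normal bundle $N_c$, which is equivariant for a non-trivial involution of $C$, also called $\iota$. We also fix a finite $\iota$-stable set $P\subset C$ such that for every $x\in P$ one has $\iota x\neq x$ and $c(x)=c(\iota x)$, and the branches of $c$ at $x$ and $\iota x$ have distinct tangent directions. The branch at $\iota x$ then defines a line $v_x\subset N_c(x)$.

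A \emph{word} of length $s$ is a sequence $(x_1,\ldots,x_s)$ in $P$ with $x_{j+1}\neq\iota x_j$ for all $j$. For $s\geq1$ their number is
\begin{equation}\label{eqn:words}
|P|\,(|P|-1)^{s-1}.
\end{equation}

An \emph{immersed family} consists of a flat proper family $\kt\to M$ of connected nodal curves of arithmetic genus zero, with $\kt$ and $M$ smooth and irreducible of dimensions $n-1$ and $n-2$, and of an unramified morphism $H:\kt\to X$. We say that it \emph{realizes} the word $(x_1,\ldots,x_s)$ if some fibre $T$ has distinct components $C_1,\ldots,C_{s+1}$, each containing exactly two nodes of $T$, which can be identified with $C$ in such a way that $H|_{C_j}=c$ and that $x_j\in C_j$ is glued to $\iota x_j\in C_{j+1}$.

\begin{proposition}\label{prop:count}
Assume that $N_c[P]$ is ample and let $W\subsetneq X$ be closed. Then there is a constant $A$ such that, for all $s\geq1$, at most $A\,(|P|-2)^{s-1}$ words of length $s$ are realized by immersed families with $H(\kt)\subset W$.
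\end{proposition}

\begin{proof}
After enlarging $W$, we may assume that it is a reduced divisor. Let $\nu:\widetilde W\to X$ be its normalization. Since $\nu$ is finite, the set $\Sigma$ of all morphisms $\gamma:C\to\widetilde W$ with $\nu\circ\gamma=c$ is finite.

Consider an immersed family with $H(\kt)\subset W$. As $\kt$ is smooth and dominates a component of $W$, the map $H$ lifts to $\widetilde H:\kt\to\widetilde W$. For any closed point $z\in\kt$ the composition
$$\hat\ko_{X,H(z)}\to\hat\ko_{\widetilde W,\widetilde H(z)}\to\hat\ko_{\kt,z}$$
is surjective. So the second map is a surjection between integral domains of dimension $n-1$, hence an isomorphism. Therefore $\widetilde H$ is \'etale, and along its image $\widetilde W$ is smooth and $\nu$ is unramified.

If the family realizes a word, we obtain elements $\gamma_j:=\widetilde H|_{C_j}\in\Sigma$. Let $\Sigma_0\subset\Sigma$ be the set of all elements that arise in this way, for some family, some word, and some $j$. For $\gamma\in\Sigma_0$ put
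$$P(\gamma):=\{x\in P\mid\gamma(x)=\gamma'(\iota x)\text{ for some }\gamma'\in\Sigma\}.$$
Here $\gamma'$ is determined by $\gamma$ and $x$, because two lifts of $c$ that agree at a point where $\nu$ is unramified coincide.

We claim that $P(\gamma)\neq P$ for all $\gamma\in\Sigma_0$. Write $\gamma=\widetilde H|_{C_j}$. The normal bundle $N_\nu=\nu^*T_X/T_{\widetilde W}$ is a line bundle near $\gamma(C)$, and
$$\deg\gamma^*N_\nu=\deg\omega_{\kt}|_{C_j}=\deg\omega_T|_{C_j}=0,$$
since $\omega_X$ is trivial and $C_j$ contains two nodes of $T$. So $c^*T_X\to\gamma^*N_\nu$ induces a surjection $\lambda:N_c\to\ko_C$. For $x\in P(\gamma)$, the branch of $c$ at $\iota x$ factors through the germ of $\widetilde W$ at $\gamma(x)$, and thus $\lambda(v_x)=0$. If $P(\gamma)=P$, then $\lambda$ would extend to a non-zero homomorphism $N_c[P]\to\ko_C$, contradicting ampleness.

Now let $(x_1,\ldots,x_s)$ be realized, with lifts $\gamma_1,\ldots,\gamma_{s+1}$. Then $x_j\in P(\gamma_j)$ and $\iota x_j\in P(\gamma_{j+1})$, and $\gamma_{j+1}$ is determined by $\gamma_j$ and $x_j$. There are at most $|\Sigma|$ choices for $\gamma_1$ and then at most $|P|-1$ for $x_1$. Each further letter $x_j$ lies in $P(\gamma_j)\setminus\{\iota x_{j-1}\}$, which has at most $|P|-2$ elements. So one can take $A=|\Sigma|\,(|P|-1)$.
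\end{proof}

In view of (\ref{eqn:words}), it remains to realize every word. This is where the involution is needed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant stable maps}\label{sec:stable}

We recall some standard facts, see \cite[Sect.\ 2]{GHS} and \cite{BHT}. Let $h:T\to X$ be an unramified morphism from a connected projective nodal curve. Formally locally on $T$, it is a regular embedding with some ideal $I$, and the modules $I/I^2$ form a locally free sheaf $N_h^*$ of rank $n-1$. The first order deformations of the stable map $h$ are given by $H^0(T,N_h)$, and there are canonical obstruction classes in $H^1(T,N_h)$. As $h$ has no infinitesimal automorphisms, its deformation functor is prorepresentable, and the stack of stable maps (see \cite{AO} for arbitrary characteristic) is Deligne--Mumford near $h$.

At a node $z\in T$ there are formal coordinates on $X$ with
$$I=(uv,z_1,\ldots,z_{n-2}).$$
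Evaluation on $uv$ gives a surjection $\tau_z:N_h\to k(z)$, unique up to scaling. A section of $N_h$ smoothes the node to first order if and only if $\tau_z$ does not vanish on it. Let $f:D\to X$ be the restriction of $h$ to the normalization $D$ of a component, and let $S\subset D$ be the preimage of the nodes. Comparing the generators of $I$ with those of the ideal $(v,z_1,\ldots,z_{n-2})$ of a branch gives
\begin{equation}\label{eqn:GHS}
N_h|_D=N_f[S],
\end{equation}
where the poles point in the direction of the other branches, and $\tau_z$ takes the polar part \cite[Lem.\ 2.6]{GHS}.

The following is a standard form of equivariant deformation theory.

\begin{lemma}\label{lem:unobs}
Let $\sigma$ be an involution of $T$ with $h\circ\sigma=\iota\circ h$. Assume that it acts as $+1$ on $H^0(T,N_h)$ and as $-1$ on $H^1(T,N_h)$. Then $h$ is unobstructed, and $\iota\circ h'\cong h'$ for every infinitesimal deformation $h'$ of $h$.
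\end{lemma}

\begin{proof}
Compose a deformation with $\iota$ and change the identification of its closed fibre with $T$ by $\sigma$. This defines an involution $\theta$ of the deformation functor, hence of the complete local ring prorepresenting it. It is trivial on the tangent space and so, as ${\rm char}(k)\neq2$, it is the identity. By naturality, the obstruction to lifting $h'$ along a small extension satisfies ${\rm ob}(h')={\rm ob}(\theta h')=-{\rm ob}(h')$, and therefore vanishes.
\end{proof}

In addition to $c$ and $P$, we now fix an unramified morphism $r:R\cong\PP^1\to X$ and points $a\in C\setminus P$ and $b\in R$. We assume that $\iota a\neq a$, that $c(a)=r(b)$, and that the two branches have distinct tangent directions there. This gives lines $v_a\subset N_c(a)$ and $v_b\subset N_r(b)$. We call these data \emph{admissible} if the following hold:
\begin{itemize}
\item[i)] $N_c\cong\ko^{\oplus n-2}\oplus\ko(-2)$, and for no $x\in P\cup\{a\}$ is $v_x$ contained in the subbundle $\ko^{\oplus n-2}$.
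\item[ii)] $N_r\cong\ko^{\oplus n-3}\oplus\ko(-1)^{\oplus2}$, and $v_b$ is not contained in $\ko^{\oplus n-3}$.
\item[iii)] $N_c[P]$ is ample.
\end{itemize}
The trivial subbundles are generated by the global sections, so they do not depend on the splittings. By symmetry, i) also holds for the line $v_{\iota a}$ defined by $\iota\circ r$.

Let $m\geq1$ and let $(x_1,\ldots,x_{m-1})$ be a word that is a palindrome, i.e.\ $x_{m-j}=x_j$. Form the chain
$$T=R\cup C_1\cup\ldots\cup C_m\cup R',$$
where the $C_j$ are copies of $C$ and $R'$ is a copy of $R$, by gluing
\begin{itemize}
\item $b\in R$ to $a\in C_1$,
\item $x_j\in C_j$ to $\iota x_j\in C_{j+1}$ for $1\leq j<m$,
\item $\iota a\in C_m$ to $b\in R'$.
\end{itemize}
Each $C_j$ carries two distinct nodes. Define $h:T\to X$ to be $r$ on $R$, $c$ on each $C_j$, and $\iota\circ r$ on $R'$. This map is unramified. Let $\sigma$ exchange $R$ and $R'$ via the identity and map $C_j$ to $C_{m+1-j}$ via $\iota$. Since the word is a palindrome, $\sigma$ respects the gluing. It is thus an involution of $T$ with $h\circ\sigma=\iota\circ h$.

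\begin{proposition}\label{prop:smooth}
For admissible data, $h:T\to X$ is a fibre of an immersed family. The general fibre of this family is a $\PP^1$ that maps birationally onto an $\iota$-invariant curve and has normal bundle $\ko^{\oplus n-2}\oplus\ko(-2)$.
\end{proposition}

\begin{proof}
Write $N=N_h$ and $K=C_1\cup\ldots\cup C_m$.

\emph{Step 1: The normal bundle.} If poles are allowed in directions not contained in a subbundle, then it remains a subbundle and the quotient acquires the poles. Let $x,x'$ be the nodes on $C_j$. By i) and ii),
\begin{equation}\label{eqn:split}
\begin{gathered}
N_c[x]\cong N_c[x']\cong N_r[b]\cong\ko^{\oplus n-2}\oplus\ko(-1),\\
N_c[x,x']\cong\ko^{\oplus n-1}.
\end{gathered}
\end{equation}
Here the extensions split because $H^1(\PP^1,\ko)=H^1(\PP^1,\ko(1))=0$. By (\ref{eqn:GHS}), $N$ is trivial on each $C_j$ and hence on the chain $K$. So $N|_K=V\otimes\ko_K$ with $V=H^0(K,N|_K)$ of dimension $n-1$. Moreover, $H^1(R,N|_R)=0$, and evaluation at the node identifies $H^0(R,N|_R)$ with a hyperplane $\Lambda\subset V$. In the same way, $R'$ yields the hyperplane $\sigma(\Lambda)$.

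\emph{Step 2: The involution is trivial on $V$.} It suffices to find a fixed point $z\in K$ of $\sigma$ at which the ideal $I\subset\hat\ko_{X,h(z)}$ has invariant generators. Note that the $(-1)$-eigenspace of $\iota$ in the cotangent space of $X$ at $h(z)$ is one-dimensional.

If $m$ is odd, let $z$ be a fixed point of $\iota$ on the middle component. It is a smooth point of $T$, and $\sigma$ acts by $-1$ on its cotangent line. So the conormal space is invariant, and averaging gives invariant generators of $I$.

If $m$ is even, let $z$ be the middle node, whose branches are exchanged by $\sigma$. Choose $u\in\hat\ko_{X,h(z)}$ that vanishes on one branch and is a parameter on the other, and put $v=\iota^*u$. The $(-1)$-eigenspace is spanned by $u-v$, so the kernel of the cotangent map of $h$ at $z$ is invariant. Lift a basis of this kernel to invariant elements $z_1,\ldots,z_{n-2}\in I$. Then $I=(uv,z_1,\ldots,z_{n-2})$, as required.

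\emph{Step 3: Unobstructedness.} By Step 2, $\sigma(\Lambda)=\Lambda$. The Mayer--Vietoris sequence for $T=R\cup K\cup R'$ therefore gives an equivariant exact sequence
$$0\to H^0(T,N)\to V\to V/\Lambda\oplus V/\Lambda\to H^1(T,N)\to0.$$
The middle map is diagonal, and $\sigma$ exchanges the two summands. So $H^0(T,N)=\Lambda$ is invariant and $H^1(T,N)$ is anti-invariant. By Lemma \ref{lem:unobs}, the stack of stable maps is smooth of dimension $n-2$ at $h$. Let $(M,0)$ be a smooth irreducible \'etale chart, with universal family $\kt\to M$ and $H:\kt\to X$.

\emph{Step 4: All nodes are smoothed.} Every node $z$ of $T$ lies on $K$, so $\tau_z$ defines a linear form on $V$. If $x,x'$ are the nodes on $C_j$, then $V=H^0(N_c[x,x'])$ and, by (\ref{eqn:split}),
$$\ker(\tau_x)=H^0(N_c[x'])=H^0(N_c)=H^0(N_c[x])=\ker(\tau_{x'}).$$
Thus all the $\tau_z$ have the same kernel $V_0\subset V$. Using the node on $R$, one finds $\Lambda\cap V_0=H^0(N_r)$, which is of dimension $n-3$. Hence no $\tau_z$ vanishes on $T_0M=\Lambda$. In other words, near each node $\kt$ is given by an equation $uv=t$, where $t\in\hat\ko_{M,0}$ has non-zero differential. So $\kt$ is smooth along $T$ and the general fibre is $\PP^1$.

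\emph{Step 5: $H$ is unramified along $T$.} The evaluation map
$$T_0M\otimes\ko_T=H^0(T,N)\otimes\ko_T\to N$$
is injective at every point. On $K$ it is the inclusion $\Lambda\subset V$, and on $R$ and $R'$ it is the inclusion of the trivial summand in (\ref{eqn:split}). Its transpose is the natural map from $N^*$ to the conormal bundle of $T\subset\kt$, which is therefore surjective. By Nakayama's lemma, at each point of $T$ the pull-back of $I$ generates the ideal of $T$ in $\kt$. As $h$ is unramified, the pull-back of the maximal ideal of $X$ then generates the maximal ideal of $\kt$.

After shrinking $M$, we thus have an immersed family. A general fibre $f:\PP^1\to X$ is unramified. It induces an \'etale map onto the normalization $\PP^1$ of its image, so it is birational onto its image. Its normal bundle has degree $-2$ and contains $\ko^{\oplus n-2}$ as a subbundle, hence it is $\ko^{\oplus n-2}\oplus\ko(-2)$. Finally, the scheme of isomorphisms between the families $H$ and $\iota\circ H$ is finite over $M$. By Lemma \ref{lem:unobs} it has a section over every infinitesimal neighbourhood of $0$. So it surjects onto $M$, and all image curves are $\iota$-invariant.
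\end{proof}

\begin{corollary}\label{cor:crit}
Suppose that $X$ carries admissible data, and let $W\subsetneq X$ be closed. Then for every $m\gg0$ there is a palindrome of length $m-1$ whose immersed family sweeps out a prime divisor not contained in $W$.
\end{corollary}

\begin{proof}
Put $s=\lfloor m/2\rfloor$. Every word of length $s$ is the beginning of a palindrome of length $m-1$, namely of $(x_1,\ldots,x_s,\ldots,x_1)$ or of $(x_1,\ldots,x_s,x_s,\ldots,x_1)$. The family attached to this palindrome by Proposition \ref{prop:smooth} realizes the given word. For $s\gg0$, the number (\ref{eqn:words}) exceeds the bound in Proposition \ref{prop:count}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curves tangent to the branch divisor}\label{sec:special}

We now construct admissible data. It takes no extra work to allow a more general base than $\PP^n$. Let $Y\subset\PP^N$ be a smooth projective variety of dimension $n\geq3$ with $\omega_Y\cong\ko_Y(-i)$, $i\geq2$. We assume:
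\begin{itemize}
\item[$(*)$] $Y$ contains rational normal curves $\Gamma$ and $\Gamma'$ through a point $o$ whose linear spans meet only in $o$, such that the normal bundle $N_\Gamma$ in $Y$ is ample and $N_{\Gamma'}$ is globally generated.
\end{itemize}
For $Y=\PP^n$ one takes two distinct incident lines. Let $\delta,\delta'$ be the degrees of the two curves and put $e=i\delta$ and $e'=i\delta'$. Then $\deg N_\Gamma=e-2\geq n-1$ and $\deg N_{\Gamma'}=e'-2\geq0$.

Let $F\in H^0(Y,\ko_Y(2i))$. Consider any two smooth rational curves $\Gamma,\Gamma'\subset Y$ of degrees $\delta,\delta'$, with $N_\Gamma$ ample, that meet in a single point $o$ and have distinct tangents there. Assume that $F(o)\neq0$ and that, as binary forms,
\begin{equation}\label{eqn:shape}
F|_\Gamma=q\,G^2\qquad\text{and}\qquad F|_{\Gamma'}=G'^2,
\end{equation}
where $q,G,G'$ have degrees $2,e-1,e'$, and $qG$ and $G'$ have only simple zeroes. Let $p_j$ be the zeroes of $G$ and $p'_j$ those of $G'$. At these points $dF$ vanishes on the tangent line of the curve. After trivializing $\ko(1)$ at the points, it thus defines linear forms
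$$\varphi_j:N_\Gamma(p_j)\to k\qquad\text{and}\qquad\varphi'_j:N_{\Gamma'}(p'_j)\to k.$$
Let $E\subset N_\Gamma$ and $E'\subset N_{\Gamma'}$ be the subsheaves of sections annihilated by all the $\varphi_j$, resp.\ all the $\varphi_j'$. Let $E_j\supset E$ be defined by omitting the condition at $p_j$. We call $(\Gamma,\Gamma')$ a \emph{good pair} for $F$ if in addition:
\begin{itemize}
\item[a)] $E_j\cong\ko^{\oplus n-1}$ for all $j$.
\item[b)] $E'\cong\ko^{\oplus n-3}\oplus\ko(-1)^{\oplus2}$.
\item[c)] The line $T_o\Gamma'\subset N_\Gamma(o)$ is not contained in the image of $H^0(E)$, and the line $T_o\Gamma\subset N_{\Gamma'}(o)$ is not contained in the image of $H^0(E')$.
\end{itemize}
For degree reasons, a) and b) force all $\varphi_j$ and $\varphi'_j$ to be non-zero. So $E$ has colength one in the trivial bundle $E_j$. Hence
\begin{equation}\label{eqn:E}
E\cong\ko^{\oplus n-2}\oplus\ko(-1),
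\end{equation}
and its trivial summand is a subbundle of each $E_j$. All these bundles are rigid and have no $H^1$, so being a good pair is an open condition in families satisfying (\ref{eqn:shape}).

\begin{lemma}\label{lem:adm}
Assume that $F$ defines a smooth divisor and has a good pair. Then the double cover $\pi:X\to Y$ given by $y^2=F$ carries admissible data, with $c$ of degree $2\delta$ and $r$ of degree $\delta'$.
\end{lemma}

\begin{proof}
The variety $X$ is smooth with trivial canonical bundle, and the fixed locus of $\iota:y\mapsto-y$ is a divisor. Let $\rho:C\to\Gamma$ be the double cover $z^2=q$. Then $C\cong\PP^1$, and $y=zG$ defines an equivariant map $c:C\to X$. It is the normalization of the curve $\pi^{-1}(\Gamma)=\{y^2=qG^2\}$, whose only singularities are ordinary nodes over the $p_j$. Let $P=\rho^{-1}\{p_1,\ldots,p_{e-1}\}$.

Since $\pi$ is flat, the normal bundle of $\pi^{-1}(\Gamma)$ is $\pi^*N_\Gamma$. By (\ref{eqn:GHS}), $N_c[P]=\rho^*N_\Gamma$, which is ample. This is iii).

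A local section $\xi$ of $\pi^*N_\Gamma$ deforms the equation of the curve to $y^2=qG^2+\varepsilon\,dF(\xi)$. So at the node over $p_j$ the functional $\tau$ is $\varphi_j$. As $\rho$ is \'etale over the $p_j$, this shows
$$N_c=\rho^*E\cong\ko^{\oplus n-2}\oplus\ko(-2).$$
For $x\in P$ over $p_j$, the line $v_x$ is the kernel of $N_c(x)\to N_c[P](x)=E_j(p_j)$. This map is injective on the trivial summand, so $v_x$ is not contained in it.

Similarly, $\pi^{-1}(\Gamma')$ is the union of $R=\{y=G'\}\cong\Gamma'$ and $\iota(R)$, with ordinary nodes over the $p'_j$. The same computation gives $N_r=E'$ for the inclusion $r:R\to X$.

Let $b\in R$ be the point over $o$ and let $a\in C$ be the point with $c(a)=r(b)$. Since $F(o)\neq0$, one has $a\notin P$ and $\iota a\neq a$, and $\pi$ is \'etale at $c(a)$. So $v_a$ and $v_b$ are identified with $T_o\Gamma'$ and $T_o\Gamma$. The remaining parts of i) and ii) are b) and c).
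\end{proof}

\begin{lemma}\label{lem:exist}
The pair $(\Gamma,\Gamma')$ in $(*)$ is good for some $F$.
\end{lemma}

\begin{proof}
Put $Z=\Gamma\cup\Gamma'$. Choose homogeneous coordinates on $\PP^N$ such that $o=(1:0:\ldots:0)$ and the two spans are the coordinate subspaces with coordinates $x_0,x_1,\ldots,x_\delta$ and $x_0,x'_1,\ldots,x'_{\delta'}$. Rational normal curves are projectively normal. Two forms $\Phi,\Phi'$ of degree $t$ on the spans that agree at $o$ are restrictions of $\Phi+\Phi'-\Phi(o)x_0^t$. So every section of $\ko_Z(t)$, $t\geq1$, comes from a form on $\PP^N$. In particular, there is an $F$ with $F(o)\neq0$ that satisfies (\ref{eqn:shape}).

Next, we show that the $\varphi_j$ and $\varphi'_j$ can be prescribed arbitrarily without changing $F|_Z$. Away from $o$, the ideal of $Z$ is generated by quadrics. Indeed, take the quadrics defining $\Gamma$ and $\Gamma'$ in their spans (which do not involve the monomial $x_0^2$), the products $x_lx'_{l'}$ with $l,l'\geq1$, and the multiples of the remaining coordinates. So if $p$ is one of the $p_j$ or $p'_j$, any conormal vector of $Z\subset Y$ at $p$ is the differential of a quadric $Q$ containing $Z$.

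Since $i\geq2$, one has $(2i-2)\delta\geq e$ and $(2i-2)\delta'\geq e'$. So on the component containing $p$ there is a section of $\ko(2i-2)$ that vanishes at $o$ and at all the other marked points, but not at $p$. Extend it by zero to $Z$ and lift it to a form $\Phi$. Adding $Q\Phi$ to $F$ changes the linear form at $p$ by an arbitrary amount and leaves the others unchanged.

It remains to check that general linear forms satisfy a)--c). Write $N_\Gamma=\bigoplus\ko(a_l)$ with $a_l\geq0$ and $\sum a_l=e-2$. Fix $j$ and distribute the other $e-2$ points among the summands, $a_l$ points to the $l$-th one. If the linear form at each point is the projection onto its summand, then $E_j$ is trivial. So a) holds for general linear forms. If $E_1$ is trivial, then $H^0(E)$ is the kernel of $\varphi_1$ in $H^0(E_1)$, and evaluation identifies $H^0(E_1)$ with both $N_\Gamma(p_1)$ and $N_\Gamma(o)$. So a general $\varphi_1$ gives a general hyperplane in $N_\Gamma(o)$, which yields the first half of c).

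On $\Gamma'$, general linear forms at $e'-2$ of the points cut out a trivial bundle in the same way. The last two are then two general linear forms on its space of sections. This gives b), and the image of $H^0(E')$ is a general subspace of codimension two in $N_{\Gamma'}(o)$, which yields the second half of c).
\end{proof}

\begin{proposition}\label{prop:general}
Under the assumption $(*)$, all $F$ in a dense Zariski open subset of $\mathcal F:=H^0(Y,\ko_Y(2i))$ have a good pair.
\end{proposition}

\begin{proof}
Let $F_0$ be as in Lemma \ref{lem:exist} and let $g_0:Z=\Gamma\cup\Gamma'\to Y$ be the inclusion. As $T_Y$ is globally generated on both components, $H^1(Z,T_Y|_Z)=0$. So ${\rm Mor}(Z,Y)$ is smooth at $g_0$, with tangent space $H^0(Z,T_Y|_Z)$. Consider
$$\mathcal I\subset\mathcal F\times{\rm Mor}(Z,Y)\times\Gamma^{e-1}\times\Gamma'^{\,e'},$$
defined near the point $(F_0,g_0,(p_j),(p'_j))$ by the vanishing of $g^*F$ and of its first derivative at each of the $e+e'-1$ marked points. All points of $\mathcal I$ in a neighbourhood of the given one yield good pairs. It thus suffices to show that $\mathcal I\to\mathcal F$ is smooth there.

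The zeroes of $g_0^*F_0$ at the marked points have order exactly two, and ${\rm char}(k)\neq2$. So moving a marked point changes the derivative of $g_0^*F_0$ at that point to first order, but not its value. By the Jacobian criterion, we only need the surjectivity of
$$H^0(Z,T_Y|_Z)\to k^{e-1}\oplus k^{e'},\qquad\xi\mapsto\bigl((\varphi_j(\xi))_j,(\varphi'_j(\xi))_j\bigr).$$

Since $H^1(E')=0$, the map $H^0(N_{\Gamma'})\to k^{e'}$ is surjective. Every section of $N_{\Gamma'}$ lifts to $T_Y|_{\Gamma'}$ and then extends to $Z$. So the projection to the second summand is surjective.

Now consider those $\xi$ that are tangent to $\Gamma'$ along $\Gamma'$. They map to zero in $k^{e'}$. As the tangent bundles of $\Gamma$ and $\Gamma'$ are globally generated, they induce on $\Gamma$ all sections of $N_\Gamma$ whose value at $o$ lies in the line $T_o\Gamma'$. These form a space of dimension $h^0(N_\Gamma)-(n-2)=e-1$. By c), a section of $E$ in this space vanishes at $o$, and so it is zero by (\ref{eqn:E}). Hence this space maps isomorphically onto $k^{e-1}$.
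\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}

The open set in Proposition \ref{prop:general} is defined by two curves of fixed degree. In particular, it does not depend on the words used in Section \ref{sec:stable}. This is what allows us to treat all degrees at once.

\begin{theorem}\label{thm:general}
Let $Y\subset\PP^N$ be a smooth projective variety of dimension $n\geq3$ with $\omega_Y\cong\ko_Y(-i)$, $i\geq2$, that satisfies $(*)$. Then for all $B$ in a dense Zariski open subset of $|\ko_Y(2i)|$, the double cover $X\to Y$ branched along $B$ contains infinitely many uniruled prime divisors.
\end{theorem}

\begin{proof}
By Bertini's theorem and Proposition \ref{prop:general}, all $B$ in a dense open set are smooth and have a good pair. By Lemma \ref{lem:adm}, $X$ then carries admissible data.

Palindromes exist in every length, e.g.\ $(x,\ldots,x)$. So for every $m\geq1$, Proposition \ref{prop:smooth} yields a prime divisor swept out by an $(n-2)$-dimensional family of immersed $\iota$-invariant rational curves of degree $2m\delta+2\delta'$ with normal bundle $\ko^{\oplus n-2}\oplus\ko(-2)$. Given a closed subset $W\subsetneq X$, Corollary \ref{cor:crit} shows that for every $m\gg0$ one of these divisors is not contained in $W$. In particular, there are infinitely many of them.
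\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Two distinct incident lines in $Y=\PP^n$ satisfy $(*)$, with $i=n+1$ and $\delta=\delta'=1$. The preceding proof with $m=d-1$ gives all the assertions.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further comments}\label{sec:comments}

Condition $(*)$ also holds for many of the conic-connected manifolds studied in \cite{IR}, i.e.\ those on which two general points are joined by a smooth conic.

\begin{theorem}
Let ${\rm char}(k)=0$. Let $Y\subset\PP^N$ be a conic-connected manifold of dimension $n\geq3$ that is covered by lines and satisfies $\omega_Y\cong\ko_Y(-i)$, $i\geq2$. Then the conclusion of Theorem \ref{thm:general} holds for $Y$.
\end{theorem}

\begin{proof}
Let $o\in Y$ be general. A line $\Gamma'$ through $o$ is free, and a smooth conic $\Gamma$ through $o$ and a second general point is very free, see \cite[II.3.11]{Ko}. If the plane of $\Gamma$ contains $\Gamma'$, then $\Gamma$ is tangent to $\Gamma'$ at $o$ or meets it a second time. Since $N_\Gamma(-o)$ is globally generated and $\Gamma'$ has codimension at least two, a general deformation of $\Gamma$ through $o$ does neither, cf.\ \cite[II.3.7]{Ko}. So $(*)$ holds.
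\end{proof}

This applies, for example, to smooth quadrics and cubics of dimension at least three and to Grassmannians of lines in $\PP^l$, $l\geq3$.

\begin{remark}\label{rem:ord}
In characteristic $p>2$, the general double cover in Theorem \ref{thm:main} is not uniruled. Indeed, $H^n(X,\ko_X)$ is spanned by the class of $y/(x_0\cdots x_n)$. The Frobenius multiplies this class by the coefficient of $(x_0\cdots x_n)^{p-1}$ in $F^{(p-1)/2}$. This coefficient is non-zero for $F=(x_0\cdots x_n)^2$ and hence for general $F$. By \cite{PZ}, a smooth projective variety with trivial canonical bundle on whose top cohomology $H^n(X,\ko_X)$ the Frobenius acts bijectively is not uniruled.
\end{remark}

The proof applies to every smooth $B\subset\PP^n$ that has one good pair of lines, and Corollary \ref{cor:crit} applies to any $X$ with admissible data of any degree. We do not know whether every smooth double cover carries such data. If so, Conjecture \ref{conj} would follow for all members of these families.

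\end{document}
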